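\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\bR{\mathbb{R}}
\def\bH{\mathbb{H}}
\def\bM{\mathbb{M}}
\def\bU{\mathbb{U}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\newcommand{\sq}[1]{[\![#1]\!]}

\begin{document}

\title{$L_p$-Theory for Parabolic SPDEs with $1<p<2$,\\
and for Backward SPDEs with Exponent Greater than Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In this article, we study the equation
$du=(Lu+f)dt+\sum_k(\Lambda^ku+g^k)dw_t^k$ on $\bR^d$, where $L$ and
$\Lambda^k$ are operators of order two and one, whose coefficients are
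random and only measurable in time. Its $W_p^2$-theory has so far
required $p\geq 2$. By means of a vector-valued parabolic
Littlewood-Paley inequality and a moment inequality for the frequency
components of the solution, we prove unique solvability for all
$1<p<2$, under the usual hypotheses on the coefficients, and we
identify the admissible class of free terms $g$. By duality, we obtain
the $W_q^2$-theory of super-parabolic backward SPDEs for all $q>2$,
when the coefficients of the martingale term are H\"older continuous
of order greater than $1-2/q$. This threshold cannot be lowered.
\end{abstract}

\section{Introduction}

The $L_p$-theory of stochastic partial differential equations, created
by Krylov (\cite{krylov96}, \cite{krylov99}), is the stochastic
counterpart of the Calder\'on-Zygmund theory of parabolic equations.
It has been extended in many directions (see \cite{NVW12}, \cite{PV19}
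and the survey \cite{AV25}). One difference with the deterministic
theory has remained: the exponent must satisfy $p\geq 2$. The
exponents $p<2$ are needed, for instance, when the initial condition
is a measure. Their conjugates $q>2$ are needed for backward
equations, if one wants to use the Sobolev embedding in dimension
$d\geq 2$.

Let $(w^k)_k$ be independent Wiener processes and let
$$Lu=a^{il}D_{il}u+b^iD_iu+cu,\qquad \Lambda^ku=\sigma^{ik}D_iu+\nu^ku,$$
where the coefficients depend on $(\omega,t,x)$ and repeated indices
are summed. The present article deals with the forward equation
\begin{equation}\label{forward}
du=(Lu+f)dt+(\Lambda^ku+g^k)dw_t^k,\qquad t\in[0,T],\ x\in\bR^d,
\end{equation}
and with the backward equation, whose unknown is the pair $(U,V)$:
\begin{equation}\label{backward}
-dU=(LU+\Lambda^kV^k+F)dt-V^kdw_t^k,\qquad U(T)=\xi .
\end{equation}

The obstacle for $p<2$ can be described as follows. Variable
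coefficients are treated by perturbation, so the class of free terms
$g$ has to contain $\sigma^iD_iu$. The class $L_p((0,T);W_p^1)$ is too
large, since an It\^o integrand must be square integrable in time. If
we require instead that $\nabla g$ be square integrable in time, then
the class is too small, since $D^2u$ is in general no more integrable
in time than $f$.

Our main result (Theorem \ref{main}) removes the restriction on $p$.
We assume that $a$ is uniformly continuous in $x$, that $\sigma$ and
$\nu$ are Lipschitz in $x$, and that the stochastic parabolicity
condition holds, as in \cite{krylov99}. Then, for every $1<p<2$,
equation (\ref{forward}) has a unique solution, and
$$E\int_0^T\|u(t)\|_{W_p^2}^pdt\leq N\Big(E\|u_0\|_{B_{p,p}^{2-2/p}}^p
+E\int_0^T\|f(t)\|_{L_p}^pdt+\|g\|_{\cG_p^1}^p\Big).$$
Here, if $g_j$ is the component of $g$ of frequency $2^j$, then
$$\|g\|_{\cG_p^s}^p=E\int_{\bR}\int_{\bR^d}\Big(\sum_{j\geq0}4^{js}\cdot
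4^j\int_{t-4^{-j}}^t|g_j(r,x)|^2dr\Big)^{p/2}dx\,dt .$$
The condition $g\in\cG_p^1$ is also necessary, already for the heat
equation (Proposition \ref{optimal}). We treat in the same way the
equation in divergence form and the adjoint equation. For these, it
suffices that $\sigma$ and $\nu$ be H\"older continuous of order
greater than $2/p-1$.

As a consequence, we solve (\ref{backward}) with
$U\in L_q(\Omega\times(0,T);W_q^2)$ for every $q>2$, when $\sigma$ and
$\nu$ are H\"older continuous of order $\alpha>1-2/q$ (Theorem
\ref{main-backward}). The conclusion is false for $\alpha<1-2/q$, even
if $L=\Delta$ and $\sigma$ depends only on $x$ (Theorem \ref{sharp}).
We do not decide the case $\alpha=1-2/q$.

The closest earlier work on (\ref{backward}) is that of Du, Qiu and
Tang \cite{DQT12}. Their general theory is restricted to $1<q\leq2$,
for the stated reason that it is derived by duality from Krylov's. They
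also have results for $q>2$, but to our knowledge neither these nor
later ones give the $W_q^2$-estimate when $\sigma$ depends on $x$.
Tang \cite{tang05} constructs classical solutions for smooth
coefficients by stochastic flows, and the $L_q$-estimates of
\cite{HLP24} concern equations without the term $\sigma^{ik}D_iV^k$.
For forward equations, space exponents below two are allowed in
\cite{antoni17}, with a time exponent which is at least two. The idea
of using local $L_2$-averages to go below $p=2$ is due to Auscher, van
Neerven and Portal \cite{ANP14}; see also \cite{PV19}. Their tent space
norms are built on cones with vertex at $t=0$, and do not give maximal
regularity for $f\in L_p((0,T)\times\bR^d)$. Optimal spaces for the
noise in the range $p\geq2$ are studied in \cite{optimal26}.

Our method has a parallel in the work of Balan \cite{balan09}. In her
$L_p$-theory for fractional noise, the moment inequality for the
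stochastic integral leaves an integral in an additional variable,
namely that of the Malliavin derivative. She keeps this integral inside
the norm of $g$, and extends Krylov's parabolic Littlewood-Paley
inequality \cite{krylov94} to the resulting vector-valued setting, by
using maximal functions in $t$ and $x$. For us, the additional variable
is the past time $r$ in the norm above, and no Malliavin calculus is
needed. We use two tools:
(1) a moment inequality, valid at each point $(t,x)$, which comes from
a weighted energy estimate and Lenglart's inequality (Theorem
\ref{moment}); and
(2) a vector-valued Littlewood-Paley inequality, valid for all $p>1$
(Theorem \ref{LP}).
The subtraction of a solution of the heat equation and the method of
continuity are used as in \cite{krylov99}.

The plan of the article is the following. Section 2 contains the
notation and some facts about time averages. In Section 3, we prove the
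moment inequality. In Section 4, we study the spaces $\cG_p^s$ and the
solution space. The forward equations are solved in Section 5, and the
backward equation in Section 6. The Littlewood-Paley inequality is
proved in the appendix.

\section{Preliminaries}

In this section, we fix the notation and collect the classical results
that we use.

Let $(\Omega,\cF,(\cF_t),P)$ be a filtered probability space satisfying
the usual conditions, on which the Wiener processes $w^k$ are defined.
We fix $T>0$ and let $\tau\in(0,T]$. Unless otherwise stated,
$$1<p\leq2,\qquad \theta:=2/p-1\in[0,1).$$
Functions take values in a separable Hilbert space (usually $\bR$ or
$l_2$), whose norm is denoted by $|\cdot|$. Constants $N$ may depend on
$d,p,T$ and the smoothness indices, but never on $\tau$.

We write $H_p^s$ and $B_{p,p}^s$ for the Bessel potential and Besov
spaces on $\bR^d$. For $1<p<\infty$, we let $\bH_p^s(\tau)$ and
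$\bH_{p,2}^s(\tau)$ be the spaces of predictable processes $h$ such that
$(1-\Delta)^{s/2}h$ lies in
$$L_p(\Omega\times(0,\tau)\times\bR^d),\quad\mbox{respectively}\quad
L_p(\Omega\times\bR^d;L_2(0,\tau)).$$
We omit $\tau$ if it is equal to $T$ or clear from the context.
{\em Functions on $(0,\tau)$ are extended to $\bR$ by zero}, and
$\|\cdot\|_p$ is the norm of $L_p(\Omega\times\bR\times\bR^d)$.

Fix a smooth even function $\psi_0$ on $\bR^d$, equal to $1$ for
$|\zeta|\leq1$ and to $0$ for $|\zeta|\geq2$. Let $S_j$ be the Fourier
multiplier with symbol $\psi_0(2^{-j}\zeta)$. Put $\Pi_0=S_0$,
$\Pi_j=S_j-S_{j-1}$ for $j\geq1$, and $h_j=\Pi_jh$. We let
$$\Phi_j(x)=2^{jd}(1+2^j|x|)^{-d-1}.$$
The spectrum of $h_j$ lies in $\{|\zeta|\leq2^{j+1}\}$, and also in
$\{|\zeta|\geq2^{j-1}\}$ if $j\geq1$. Hence $D^\gamma h_j$ is the
convolution of $2^{j|\gamma|}h_j$ with a Schwartz kernel of scale
$2^{-j}$. For $j\geq1$, $h_j$ is such a convolution of
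$2^{-j}\nabla h_j$. In particular,
\begin{equation}\label{bernstein}
|D^\gamma h_j|\leq N2^{j|\gamma|}\Phi_j*|h_j|,\qquad
|h_j|\leq N2^{-j}\Phi_j*|\nabla h_j|\quad(j\geq1).
\end{equation}

Let $\bM_t$ and $\bM_x$ be the Hardy-Littlewood maximal operators in
$t$ and $x$, and let $T_t$ be the heat semigroup. We use the following
facts, in which $1<p<\infty$.

\begin{itemize}
\item[(F1)] The norm of $h$ in $H_p^s$ is equivalent to the $L_p$-norm
of $(\sum_j4^{js}|h_j|^2)^{1/2}$, also for Hilbert-space valued $h$
(see \cite{triebel78}).

\item[(F2)] The operators $\bM_t$ and $\bM_x$, acting componentwise,
are bounded on $L_p(l_2)$ (see \cite{FS71}). Moreover,
$\Phi_j*|h|\leq N\bM_xh$.

\item[(F3)] The solution of $\partial_ty=\Delta y+f$, $y(0)=y_0$
satisfies
$$\int_0^T\big(\|y\|_{H_p^n}^p+\|\partial_ty\|_{H_p^{n-2}}^p\big)dt\leq
N\Big(\|y_0\|_{B_{p,p}^{n-2/p}}^p+\int_0^T\|f\|_{H_p^{n-2}}^pdt\Big).$$
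The quantity $(\int_0^1\|T_ty_0\|_{H_p^n}^pdt)^{1/p}$ is an equivalent
norm in $B_{p,p}^{n-2/p}$ (see \cite{triebel78}, \cite{krylov99}).

\item[(F4)] Let $X$ and $B$ be continuous adapted nondecreasing
processes starting at $0$, with $EX_\vartheta\leq EB_\vartheta$ for all
bounded stopping times $\vartheta$. Then $EX_t^r\leq N_rEB_t^r$ for
$0<r\leq1$ (see \cite{lenglart77}).
\end{itemize}

For a function $F$, and for a sequence $F=(F_j)_{j\geq0}$, we define
$$A_jF(t,x)=\Big(4^j\int_{t-4^{-j}}^t|F(r,x)|^2dr\Big)^{1/2},\qquad
\sq{F}_s=\Big\|\Big(\sum_j4^{js}(A_jF_j)^2\Big)^{1/2}\Big\|_p .$$

\begin{lemma}\label{averages}
For functions which vanish for $t\notin(0,\tau)$, we have:

a) $\|A_mF\|_p\leq\|A_jF\|_p\leq2^{(m-j)\theta}\|A_mF\|_p$ if $m\geq j$;

b) $\|(\sum_j|F_j|^2)^{1/2}\|_p\leq N\sq{F}_0$, and
$\sq{F}_0\leq N\|(\sum_j|F_j|^2)^{1/2}\|_{L_p(\Omega\times\bR^d;L_2(0,\tau))}$;

c) $\|A_0F\|_p$ is equivalent to
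$\|F\|_{L_p(\Omega\times\bR^d;L_2(0,\tau))}$;

d) $\sq{(\Phi_j*|F_j|)_j}_s\leq N\sq{F}_s$.
\end{lemma}

\noindent{\bf Proof:} a) Let $R=4^{m-j}$ and $x_i=A_mF(t-i4^{-m},x)$
for $0\leq i<R$. Then $(A_jF)^2(t,x)=R^{-1}\sum_ix_i^2$. Since
$p\leq2$,
$$R^{-1}\sum_ix_i^p\leq(A_jF)^p(t,x)\leq R^{-p/2}\sum_ix_i^p .$$
We integrate, and note that $R^{1/p-1/2}=2^{(m-j)\theta}$.

b) Let $p'=p/(p-1)\geq2$. For any sequence $G$, Fubini's theorem and
the Cauchy-Schwarz inequality give
$$\int\sum_j|F_j||G_j|dt\leq\int\Big(\sum_j(A_jF_j)^2\Big)^{1/2}
\Big(\sum_j(A_jG_j)^2\Big)^{1/2}dt .$$
For $\phi\geq0$, we have
$\int\phi\sum_j(A_jG_j)^2dt\leq2\int\bM_t\phi\sum_j|G_j|^2dt$. As
$\bM_t$ is bounded on $L_{(p'/2)'}$, it follows that
$$\Big\|\Big(\sum_j(A_jG_j)^2\Big)^{1/2}\Big\|_{p'}\leq
N\Big\|\Big(\sum_j|G_j|^2\Big)^{1/2}\Big\|_{p'}.$$
The first inequality follows by duality. For the second, we use
H\"older's inequality on $(0,T+1)$, outside of which $A_jF_j$ vanishes,
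and the identity $\int(A_jF_j)^2dt=\int|F_j|^2dt$.

c) One inequality is a case of b). For the other, note that
$\|F(\cdot,x)\|_{L_2(0,\tau)}\leq\sum_{0\leq i\leq T+1}A_0F(t+i,x)$ for
every $t\in(0,1)$.

d) By Minkowski's inequality,
$A_j(\Phi_j*|F_j|)\leq\Phi_j*A_jF_j\leq N\bM_xA_jF_j$. We apply (F2).
$\Box$

\section{The Moment Inequality}

The goal of this section is to estimate the frequency components of a
solution near a fixed point $(t,x)$. We use only the $L_2$-structure of
the equation. The exponent $p$ enters through (F4).

For parameters $\eta,\lambda\in(0,1]$, we let
$\varphi_j(y)=2^{jd}(1+\eta^24^j|y|^2)^{-2d}$ and
\begin{equation}\label{def-C}
C_jF(t,x)=\Big(4^j\int_{-\infty}^te^{-\lambda4^j(t-r)}\int_{\bR^d}
|F(r,y)|^2\varphi_j(x-y)dy\,dr\Big)^{1/2}.
\end{equation}
Let $X=L_2(\bR^d,(1+|y|^2)^{-2d}dy)$. Each weight
$\varphi_j(x-\cdot)$ defines an equivalent norm on $X$.

We say that a pair of predictable coefficients $(a,\sigma)$, with $a$
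symmetric, is {\bf parabolic} if, for all $(\omega,t,x)$ and
$\zeta\in\bR^d$,
\begin{equation}\label{parabolic}
|a|\leq K,\qquad|\sigma|\leq K,\qquad
2a^{il}\zeta_i\zeta_l-\sum_k(\sigma^{ik}\zeta_i)^2\geq\kappa|\zeta|^2 .
\end{equation}
The constants $\kappa\in(0,1]$ and $K\geq d$ are fixed from now on.

\begin{theorem}\label{moment}
Let $(\bar a,\bar\sigma)$ be parabolic, with $|\nabla\bar a|\leq K_1$.
There exist $\eta,\lambda,N_0$, depending only on $d,p,\kappa,K$, and
an integer $J\geq1$, depending also on $K_1$, with the following
property.

For $j\geq J$, let $z_j$ be a continuous adapted $X$-valued process on
$[0,\tau]$, with spectrum in $\{2^{j-1}\leq|\zeta|\leq2^{j+1}\}$, such
that $z_j(0)=0$ and
$$dz_j=(\bar a^{il}D_{il}z_j+P_j)dt+(\bar\sigma^{ik}D_iz_j+Q_j^k)dw_t^k,$$
where $P_j$ and $Q_j$ are predictable, with square integrable paths in
$X$. Then, for every $n\in\bR$ and at every point $(t,x)$,
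$$E\Big(\sum_{j\geq J}4^{jn}(A_jz_j)^2\Big)^{p/2}\leq N_0\,
E\Big(\sum_{j\geq J}\big[4^{j(n-2)}(C_jP_j)^2+4^{j(n-1)}(C_jQ_j)^2\big]\Big)^{p/2}.$$
\end{theorem}

\noindent{\bf Proof:} Fix $t>0$ and $x$. Let $\|\cdot\|_j$ and
$(\cdot,\cdot)_j$ be the norm and the inner product in $L_2$ with the
weight $\varphi_j(x-\cdot)$. We have
$$|\nabla\varphi_j|\leq4d\eta2^j\varphi_j,\qquad
\varphi_j(y)\leq N(1+2^j|y-y'|)^{4d}\varphi_j(y').$$
By the second relation, convolution with a Schwartz kernel of scale
$2^{-j}$ is bounded for $\|\cdot\|_j$, uniformly in $j$ and $\eta$.
Therefore all derivatives of $z_j$ lie in $X$, and
\begin{equation}\label{weighted}
\|z_j\|_j\leq N2^{-j}\|\nabla z_j\|_j,\qquad|z_j(r,x)|\leq N\|z_j(r)\|_j,
\end{equation}
with $N=N(d)$. The second bound follows from the Cauchy-Schwarz
inequality.

By It\^o's formula, the drift of $\|z_j\|_j^2$ is
$$I_j=2(z_j,\bar a^{il}D_{il}z_j+P_j)_j+\|\bar\sigma^iD_iz_j+Q_j\|_j^2 .$$
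Integration by parts and Young's inequality give
\begin{eqnarray*}
2(z_j,\bar a^{il}D_{il}z_j)_j&\leq&-2(\bar a^{il}D_iz_j,D_lz_j)_j
+N(K_1+\eta2^j)\|z_j\|_j\|\nabla z_j\|_j,\\
\|\bar\sigma^iD_iz_j+Q_j\|_j^2&\leq&\|\bar\sigma^iD_iz_j\|_j^2
+\frac\kappa2\|\nabla z_j\|_j^2+N\|Q_j\|_j^2 .
\end{eqnarray*}
Using (\ref{parabolic}) and (\ref{weighted}), we get
$$I_j\leq\Big(-\frac\kappa2+N(K_12^{-j}+\eta)\Big)\|\nabla z_j\|_j^2
+2\|z_j\|_j\|P_j\|_j+N\|Q_j\|_j^2,$$
with $N=N(d,\kappa,K)$. We choose $\eta$ and $J$ such that
$N\eta\leq\kappa/8$ and $NK_12^{-J}\leq\kappa/8$. By (\ref{weighted})
again, there is $\lambda=\lambda(d,\kappa)\in(0,1]$ such that
$$I_j\leq-2\lambda4^j\|z_j\|_j^2+N\big(4^{-j}\|P_j\|_j^2+\|Q_j\|_j^2\big),
\qquad j\geq J .$$

Let $e_j(r)=4^{jn}e^{-\lambda4^j(t-r)}$ and $J'>J$. We apply It\^o's
formula to the nonnegative process $\sum_{j=J}^{J'}e_j\|z_j\|_j^2$, and
obtain, for $s\leq t\wedge\tau$,
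$$\lambda\sum_{j=J}^{J'}\int_0^se_j4^j\|z_j\|_j^2dr\leq
N\sum_{j=J}^{J'}\int_0^se_j\big(4^{-j}\|P_j\|_j^2+\|Q_j\|_j^2\big)dr+M_s,$$
where $M$ is a continuous local martingale with $M_0=0$. By
localization, the two sums satisfy the hypothesis of (F4). We use (F4)
with exponent $p/2$ at time $t\wedge\tau$, and let $J'\to\infty$. This
gives the desired inequality with $C_jz_j$ in place of $A_jz_j$.
Finally, $A_jz_j\leq NC_jz_j$ by (\ref{weighted}). $\Box$

\section{Stochastic Banach Spaces}

In this section, we introduce first the spaces of the free terms $g$,
and then the solution space.

\subsection{The spaces of free terms}

\begin{definition}
For $s\in\bR$, we denote by $\cG_p^s(\tau)$ the set of all predictable
processes $h$ on $(0,\tau)$, with values in the tempered distributions,
such that
$$\|h\|_{\cG_p^s(\tau)}:=\sq{(h_j)_j}_s<\infty .$$
\end{definition}

Note that $\cG_2^s=\bH_2^s$. For $p<2$, the next result places
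$\cG_p^s$ between the two classes discussed in the introduction.

\begin{proposition}\label{embed}
Let $s\in\bR$ and $\varepsilon>0$.

a) We have the continuous inclusions
$\cG_p^{s+\theta+\varepsilon}\subset\bH_{p,2}^s\subset\cG_p^s\subset\bH_p^s$.

b) The norm $\|h\|_{\cG_p^{s+1}}$ is equivalent to
$\|h\|_{\cG_p^s}+\|\nabla h\|_{\cG_p^s}$.

c) $\cG_p^s$ is a Banach space, and $S_Jh\to h$ in $\cG_p^s$ for every
$h\in\cG_p^s$.
\end{proposition}

\noindent{\bf Proof:} a) The last two inclusions follow from Lemma
\ref{averages}.(b) and (F1). By Lemma \ref{averages}.(a),(c),
$$\|h\|_{\bH_{p,2}^s}\leq N\sum_j2^{js}\|A_0h_j\|_p\leq
N\sum_j2^{j(s+\theta)}\|A_jh_j\|_p\leq N\|h\|_{\cG_p^{s+\theta+\varepsilon}} .$$

b) This follows from (\ref{bernstein}) and Lemma \ref{averages}.(d).

c) A Cauchy sequence converges in $\bH_p^s$, and then in $\cG_p^s$ by
Fatou's lemma. Next, $\Pi_j(h-S_Jh)$ vanishes for $j<J$, and is bounded
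by $N\Phi_j*|h_j|$ for $j\geq J$. We conclude by Lemma
\ref{averages}.(d) and dominated convergence. $\Box$

\vspace{3mm}

Let $C^\alpha$ be the H\"older space on $\bR^d$. For integer $\alpha$,
we require that the derivatives of order $\alpha-1$ be Lipschitz. For a
predictable function $\beta$ with values in $\bR$ or $l_2$, we let
$|\beta|_\alpha=\sup_{\omega,t}\|\beta(t)\|_{C^\alpha}$ and
$|\beta|_0=\sup|\beta|$. The next result explains the role of the
exponent $\theta$. Its proof uses the frequency splitting of Bony
\cite{bony81}.

\begin{proposition}\label{commutator}
Let $s\in\bR$, $0<\varepsilon<1$ and
$\alpha>\max(s,\varepsilon,\theta-s+\varepsilon)$. Let
$h\in\cG_p^{s-\varepsilon}$ be real-valued and $|\beta|_\alpha<\infty$.
Assume either that $h\in\bH_p^0$, or that all the $x$-derivatives of
$\beta$ are bounded. Then there is a sequence $\Gamma=(\Gamma_j)_j$ of
nonnegative functions such that
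$$|\Pi_j(\beta h)-\beta h_j|\leq\Phi_j*\Gamma_j,\qquad
\sq{\Gamma}_s\leq N|\beta|_\alpha\|h\|_{\cG_p^{s-\varepsilon}} .$$
Consequently,
\begin{equation}\label{multiplier}
\|\beta h\|_{\cG_p^s}\leq|\beta|_0\|h\|_{\cG_p^s}
+N|\beta|_\alpha\|h\|_{\cG_p^{s-\varepsilon}} .
\end{equation}
\end{proposition}

\noindent{\bf Proof:} We may assume that $|\beta|_\alpha=1$. We write
$h=\sum_mh_m$, and estimate
$$Z_{jm}=\Pi_j(\beta h_m)-\beta\,\Pi_jh_m .$$
If $|j-m|\leq3$, we use the kernel $k_j$ of $\Pi_j$:
$$|Z_{jm}(y)|\leq\int|k_j(y-y')||\beta(y')-\beta(y)||h_m(y')|dy'
\leq N2^{-j(\alpha\wedge1)}\Phi_j*|h_m|(y).$$
If $|j-m|>3$, let $r=j\vee m$. Considering the spectra, we see that
$\Pi_jh_m=0$ and $\Pi_j(h_mS_{r-3}\beta)=0$. Since
$|\beta-S_{r-3}\beta|\leq N2^{-r\alpha}$, we get
$$|Z_{jm}|\leq N2^{-r\alpha}\Phi_j*|h_m| .$$

Hence we can take $\Gamma_j=N\sum_m\gamma_{jm}|h_m|$, where
$\gamma_{jm}$ is $2^{-j(\alpha\wedge1)}$ in the first case and
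$2^{-r\alpha}$ in the second. By Lemma \ref{averages}.(a),
$$\sq{\Gamma}_s\leq N\sum_{j,m}2^{js}\gamma_{jm}\|A_jh_m\|_p\leq
N\|h\|_{\cG_p^{s-\varepsilon}}\sum_{j,m}\gamma_{jm}
2^{(j-m)s+m\varepsilon+(m-j)^+\theta}.$$
The parts of the last sum with $|j-m|\leq3$, $m<j-3$ and $m>j+3$ are
bounded, respectively, by constant multiples of
$$\sum_j2^{j(\varepsilon-\alpha\wedge1)},\qquad
\sum_jj2^{-j\alpha}(2^{js}+2^{j\varepsilon}),\qquad
\sum_mm2^{m(\varepsilon-\alpha)}(1+2^{m(\theta-s)}).$$
These series converge by hypothesis. Relation (\ref{multiplier}) follows
from Lemma \ref{averages}.(d). $\Box$

\subsection{The solution space}

We let $\bU_p^n=L_p(\Omega,\cF_0;B_{p,p}^{n-2/p})$.

\begin{definition}
We write $u\in\cH_p^n(\tau)$ if $u\in\cG_p^n(\tau)$, and there exist
$u_0\in\bU_p^n$, $F\in\bH_p^{n-2}(\tau)$ and an $l_2$-valued
$G\in\cG_p^{n-1}(\tau)$ such that, with probability $1$,
\begin{equation}\label{ito-process}
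u(t)=u_0+\int_0^tF(r)dr+\int_0^tG^k(r)dw_r^k,\qquad t\leq\tau .
\end{equation}
We define
$$\|u\|_{\cH_p^n(\tau)}=\|u\|_{\cG_p^n(\tau)}+\|u_0\|_{\bU_p^n}
+\|F\|_{\bH_p^{n-2}(\tau)}+\|G\|_{\cG_p^{n-1}(\tau)} .$$
\end{definition}

Since $\theta<1$, Proposition \ref{embed} shows that
$G\in\bH_{p,2}^{n-2}$. We apply $(1-\Delta)^{(n-2)/2}$ and use the
Burkholder-Davis-Gundy inequality for each $x$. This shows that the
right-hand side of (\ref{ito-process}) is a well-defined element of
$L_p(\Omega;C([0,\tau];H_p^{n-2}))$, which depends continuously on
$(u_0,F,G)$. In particular, $\cH_p^n(\tau)$ is a Banach space.

The following lemma shows that solutions of the deterministic heat
equation lie in $\cG_p^n$, although $f$ is only $p$-integrable in time.

\begin{lemma}\label{heat}
Let $f\in\bH_p^{n-2}(\tau)$ and $u_0\in\bU_p^n$. The solution of
$\partial_ty=\Delta y+f$, $y(0)=u_0$ lies in $\cH_p^n(\tau)$, and
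$$\|y\|_{\cH_p^n(\tau)}\leq N\big(\|f\|_{\bH_p^{n-2}(\tau)}+\|u_0\|_{\bU_p^n}\big).$$
\end{lemma}

\noindent{\bf Proof:} We solve the equation on $(0,\tau+1)$, and
reflect the solution evenly to $(-1,0)$. Let $\tilde y$ be the resulting
function on $(-1,\tau+1)$. We extend $\tilde y$ and $\partial_t\tilde y$
by zero outside this interval. For $t\in(0,\tau+1)$ and
$I=(t-4^{-j},t)$, we have
$$A_jy_j(t,x)\leq\sup_I|\tilde y_j(\cdot,x)|\leq
4^j\int_I|\tilde y_j|dr+\int_I|\partial_t\tilde y_j|dr\leq
2\bM_t\tilde y_j+2\cdot4^{-j}\bM_t\partial_t\tilde y_j .$$
The result follows from (F2), (F1) and (F3). $\Box$

\vspace{3mm}

Terms of lower order will be removed with the help of the next lemma.

\begin{lemma}\label{gronwall}
For any $\varepsilon,\delta>0$, there is a constant $N$ such that, for
all $u\in\cH_p^n(\tau)$ with $u(0)=0$,
$$\|u\|_{\cG_p^{n-\varepsilon}(\tau)}^p\leq\delta\|u\|_{\cH_p^n(\tau)}^p
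+N\int_0^\tau\|u\|_{\cH_p^n(r)}^pdr .$$
\end{lemma}

\noindent{\bf Proof:} We have
$$\|u\|_{\cG_p^{n-\varepsilon}}\leq\sum_{j\leq J}2^{j(n-\varepsilon)}
\|A_ju_j\|_p+N2^{-J\varepsilon}\|u\|_{\cG_p^n},$$
so it suffices to treat $\|A_ju_j\|_p$ for one fixed $j$. Let
$m(r)=E\int\sup_{t\leq r}|u_j(t,x)|^pdx$. By (\ref{ito-process}), the
Burkholder-Davis-Gundy inequality and Lemma \ref{averages}.(a),(c), we
have $m(r)\leq N_j\|u\|_{\cH_p^n(r)}^p$. For any $\delta'>0$,
$$\Big(\int_0^\tau|u_j|^2dr\Big)^{p/2}\leq
\big(\sup_{r\leq\tau}|u_j|^p\big)^{1-p/2}\Big(\int_0^\tau|u_j|^pdr\Big)^{p/2}
\leq\delta'\sup_{r\leq\tau}|u_j|^p+N\int_0^\tau|u_j|^pdr .$$
Hence
$\|A_ju_j\|_p^p\leq\|A_0u_j\|_p^p\leq N\delta'm(\tau)+N_{\delta'}\int_0^\tau m(r)dr$,
where the first constant does not depend on $\delta'$. $\Box$

\section{The Main Result}

We begin with an estimate for smooth coefficients. Its leading constant
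does not depend on their smoothness.

\begin{proposition}\label{smooth}
Let $n\in\bR$ and $0<\varepsilon<1$. Let $(\bar a,\bar\sigma)$ be
parabolic, with bounded $x$-derivatives of every order. Suppose that
$u\in\cH_p^n(\tau)$, $u(0)=0$ and
$$du=(\bar a^{il}D_{il}u+f)dt+(\bar\sigma^{ik}D_iu+g^k)dw_t^k .$$
Let $y$ be the solution of $\partial_ty=\Delta y+f$, $y(0)=0$. Then
$$\|u\|_{\cG_p^n}\leq N_0\big(\|y\|_{\cG_p^n}+\|g\|_{\cG_p^{n-1}}\big)
+N_1\|u\|_{\cG_p^{n-\varepsilon}},$$
where $N_0$ depends only on $d,p,n,\kappa,K$, and $N_1$ depends also on
$\varepsilon$ and on the bounds for the derivatives.
\end{proposition}

\noindent{\bf Proof:} Let $z=u-y$. Then $z_j$ satisfies the equation of
Theorem \ref{moment}, with
\begin{eqnarray*}
P_j&=&\bar a^{il}D_{il}y_j-\Delta y_j
+\big[\Pi_j(\bar a^{il}D_{il}u)-\bar a^{il}D_{il}u_j\big],\\
Q_j&=&\bar\sigma^iD_iy_j+g_j
+\big[\Pi_j(\bar\sigma^iD_iu)-\bar\sigma^iD_iu_j\big].
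\end{eqnarray*}
We apply Proposition \ref{commutator} to the two brackets, with
$\alpha=|n|+5$, and with $s=n-2$ and $s=n-1$ respectively. Together
with (\ref{bernstein}), this gives
$$|P_j|\leq\Phi_j*\big(N4^j|y_j|+\Gamma_j\big),\qquad
|Q_j|\leq\Phi_j*\big(N2^j|y_j|+N|g_j|+\Gamma_j'\big),$$
where $N=N(d,K)$ and
$\sq{\Gamma}_{n-2}+\sq{\Gamma'}_{n-1}\leq N_1\|u\|_{\cG_p^{n-\varepsilon}}$.

By Lemma \ref{averages}.(a),(c), the functions convolved with $\Phi_j$
lie in $L_p(\bR^d;L_2(0,\tau))$ a.s. Hence the $L_2(0,\tau)$-norms of
$P_j$ and $Q_j$ are bounded in $x$, and their paths are square
integrable in $X$. Also, $z_j$ is continuous with values in $L_\infty$,
by Bernstein's inequality. Thus Theorem \ref{moment} applies.

We integrate its conclusion over $(t,x)$, and use Theorem \ref{LP} for
each $\omega$:
$$\sq{(1_{\{j\geq J\}}z_j)_j}_n\leq
N_0\big(\|y\|_{\cG_p^n}+\|g\|_{\cG_p^{n-1}}\big)
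+N_1\|u\|_{\cG_p^{n-\varepsilon}} .$$
To finish, we write $u_j=z_j+y_j$ for $j\geq J$, and note that
$$\sq{(1_{\{j<J\}}u_j)_j}_n\leq2^{J\varepsilon}\|u\|_{\cG_p^{n-\varepsilon}}.
\qquad\Box$$

We now state the hypotheses. All coefficients are predictable, and
$0<\alpha\leq1$.

\begin{itemize}
\item[(A1)] The pair $(a,\sigma)$ is parabolic, and $|b|,|c|\leq K$.
\item[(A2)] The coefficient $a$ is uniformly continuous in $x$, with a
modulus of continuity which does not depend on $(\omega,t)$.
\item[(A3)] $|\sigma|_\alpha\leq K$ and $|\nu|_\alpha\leq K$.
\end{itemize}

We consider the equation
\begin{equation}\label{general}
du=(\cL u+f)dt+(\cM^ku+g^k)dw_t^k,\qquad u(0)=u_0,
\end{equation}
in three cases, which are labeled by the order $n$ of the solution:
$$\begin{array}{lll}
n=2:&\cL u=Lu,&\cM^ku=\Lambda^ku;\\[1mm]
n=1:&\cL u=D_i(a^{il}D_lu)+b^iD_iu+cu,&\cM^ku=\Lambda^ku;\\[1mm]
n=0:&\cL u=D_{il}(a^{il}u)-D_i(b^iu)+cu,&\cM^ku=-D_i(\sigma^{ik}u)+\nu^ku .
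\end{array}$$
In the last case, $\cL=L^*$ and $\cM^k=(\Lambda^k)^*$ are the formal
adjoints.

\begin{theorem}\label{main}
Let $1<p\leq2$ and $n\in\{0,1,2\}$. Assume (A1)-(A3), with $\alpha=1$
if $n=2$, and with $\alpha>2/p-1$ if $n\in\{0,1\}$. Then, for any
$$f\in\bH_p^{n-2},\qquad g\in\cG_p^{n-1}\qquad\mbox{and}\qquad u_0\in\bU_p^n,$$
equation (\ref{general}) has a unique solution $u\in\cH_p^n$. It
satisfies
\begin{equation}\label{main-estimate}
\|u\|_{\bH_p^n}+\|u\|_{\cH_p^n}\leq
N\big(\|f\|_{\bH_p^{n-2}}+\|g\|_{\cG_p^{n-1}}+\|u_0\|_{\bU_p^n}\big),
\end{equation}
where $N$ depends only on $d,p,T,\kappa,K,\alpha$ and the modulus of
continuity of $a$. For the heat equation ($\cL=\Delta$, $\cM=0$), the
same is true for all $n\in\bR$.
\end{theorem}

\noindent{\bf Proof:} We fix $\varepsilon>0$ with
$\theta+2\varepsilon<\alpha$.

{\em Step 1. (Decomposition of the operators.)} Let $\rho>0$. We
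mollify $a$ and $\sigma$ in $x$, with the same nonnegative kernel, so
that $|a-\bar a|+|\sigma-\bar\sigma|\leq\rho$. The pairs
$(\bar a,\pm\bar\sigma)$ are parabolic by Jensen's inequality. We claim
that
$$\cL u=\bar a^{il}D_{il}u+R_1u+R_2u,\qquad\cM u=\pm\bar\sigma^iD_iu+R_3u,$$
with the minus sign only for $n=0$, and that, on every interval
$(0,\tau)$,
\begin{eqnarray}
\label{R13}\|R_1u\|_{\bH_p^{n-2}}+\|R_3u\|_{\cG_p^{n-1}}&\leq&
N\rho\|u\|_{\cG_p^n}+N_\rho\|u\|_{\cG_p^{n-\varepsilon}},\\
\label{R2}\|R_2u\|_{\bH_p^{n-1}}&\leq&N_\rho\|u\|_{\cG_p^n},
\end{eqnarray}
where $N$ does not depend on $\rho$. For $R_1$ and $R_2$ below, these
bounds are immediate from the inclusion $\cG_p^s\subset\bH_p^s$. So we
only discuss $R_3$.

If $n=2$, we take $R_1u=(a-\bar a)^{il}D_{il}u+b^iD_iu+cu$, $R_2=0$ and
$$R_3u=(\sigma-\bar\sigma)^iD_iu+\nu u .$$
By Proposition \ref{embed}.(b), we must estimate $R_3u$ and
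$\nabla R_3u$ in $\cG_p^0$. To the term
$(\sigma-\bar\sigma)^iD_i\nabla u$ we apply (\ref{multiplier}) with
$s=0$. Every other term is the product of a bounded function with $u$
or $\nabla u$. By Proposition \ref{embed}.(a), its norm in $\cG_p^0$ is
at most
$N\|u\|_{\bH_{p,2}^1}\leq N\|u\|_{\cG_p^{2-\varepsilon}}$, since
$1+\theta<2-\varepsilon$.

If $n=1$, we take $R_1u=D_i((a-\bar a)^{il}D_lu)$ and
$R_2u=(D_i\bar a^{il})D_lu+b^iD_iu+cu$, with the same $R_3$. Both terms
of $R_3u$ are estimated by (\ref{multiplier}) with $s=0$.

If $n=0$, we take $R_1u=D_{il}((a-\bar a)^{il}u)$ and
\begin{eqnarray*}
R_2u&=&D_{il}(\bar a^{il}u)-\bar a^{il}D_{il}u-D_i(b^iu)+cu,\\
R_3u&=&-D_i((\sigma-\bar\sigma)^iu)+(\nu-D_i\bar\sigma^i)u .
\end{eqnarray*}
For the first term of $R_3u$, we use Proposition \ref{embed}.(b) and
(\ref{multiplier}) with $s=0$. The second term is bounded in
$\cG_p^{-\varepsilon}\subset\cG_p^{-1}$ by
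$N_\rho\|u\|_{\cG_p^{-\varepsilon}}$, by (\ref{multiplier}) with
$s=-\varepsilon$.

This proves the claim. Applying also (\ref{multiplier}) to
$\bar\sigma$, we see that the operators $\cL:\cG_p^n\to\bH_p^{n-2}$ and
$\cM:\cG_p^n\to\cG_p^{n-1}$ are bounded. By Lemma \ref{heat}, we can
subtract $T_tu_0$ from $u$. Hence we assume from now on that $u_0=0$.

{\em Step 2. (A priori estimate.)} Let $u\in\cH_p^n$ be a solution, and
put $D=\|f\|_{\bH_p^{n-2}}+\|g\|_{\cG_p^{n-1}}$. Let $y'$ and $y''$
solve the deterministic heat equation with zero initial condition and
right-hand sides $f+R_1u$ and $R_2u$, respectively. By Proposition
\ref{smooth}, Lemma \ref{heat} and (\ref{R13}),
$$\|u\|_{\cG_p^n(\tau)}\leq N\big(D+\rho\|u\|_{\cG_p^n(\tau)}
+\|y''\|_{\cG_p^n(\tau)}\big)+N_\rho\|u\|_{\cG_p^{n-\varepsilon}(\tau)},$$
where $N$ does not depend on $\rho$. We fix $\rho$ with $N\rho\leq1/2$.
Since $\cL$ and $\cM$ are bounded, we obtain
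$$\|u\|_{\cH_p^n(\tau)}\leq N\big(D+\|y''\|_{\cG_p^n(\tau)}
+\|u\|_{\cG_p^{n-\varepsilon}(\tau)}\big).$$
By Lemma \ref{heat} and (\ref{R2}),
$\|y''\|_{\cH_p^{n+1}(r)}\leq N\|u\|_{\cH_p^n(r)}$ for all $r\leq T$.
We apply Lemma \ref{gronwall} to $u\in\cH_p^n$ and to
$y''\in\cH_p^{n+1}$, with $\delta$ small:
$$\|u\|_{\cH_p^n(\tau)}^p\leq ND^p+N\int_0^\tau\|u\|_{\cH_p^n(r)}^pdr,
\qquad\tau\leq T .$$
Gronwall's lemma and Proposition \ref{embed}.(a) give
(\ref{main-estimate}), and therefore uniqueness. For the heat equation,
this step applies to any $n$, with $R_1=R_2=R_3=0$.

{\em Step 3. (Existence.)} We consider first the heat equation. The
process $W(t)=\int_0^tS_Jg^kdw^k$ lies in
$L_p(\Omega\times\bR^d;C([0,T]))$ and has bounded spectrum. So it
belongs to $\cH_p^s$ for all $s$. Let $y$ solve
$\partial_ty=\Delta y+\Delta W+f$, $y(0)=0$. By Lemma \ref{heat},
$W+y\in\cH_p^n$, and this is a solution with data $(f,S_Jg)$. By Step 2
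and Proposition \ref{embed}.(c), these solutions converge in $\cH_p^n$
as $J\to\infty$. The limit is a solution with data $(f,g)$.

In the general case, the operators $\mu\cL+(1-\mu)\Delta$ and $\mu\cM$,
$0\leq\mu\leq1$, have the same form as $\cL$ and $\cM$. They satisfy
(A1)-(A3) with the same constants. Hence the estimate of Step 2 is
uniform in $\mu$, and the method of continuity gives a solution for
$\mu=1$. $\Box$

\begin{remark}
{\rm Finite measures on $\bR^d$ belong to $B_{p,p}^{-2/p}$ when
$p<1+2/d$. For these exponents, the case $n=0$ gives an $L_p$-solution
of the stochastic Fokker-Planck equation which starts from any
(non-random) finite measure, for instance a point mass. If $d\geq2$,
all such exponents are smaller than $2$.}
\end{remark}

\begin{corollary}\label{trace}
If $u\in\cH_p^n$, then
$E\|u(T)\|_{B_{p,p}^{n-2/p}}^p\leq N\|u\|_{\cH_p^n}^p$.
\end{corollary}

\noindent{\bf Proof:} With the notation of (\ref{ito-process}), $u$
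solves the stochastic heat equation with $f=F-\Delta u$ and $g=G$. We
extend $f$ and $g$ by zero, and apply Theorem \ref{main} on $(0,T+1)$.
The solution equals $T_{t-T}u(T)$ for $t>T$. We conclude by (F3).
$\Box$

\vspace{3mm}

We now show that the class of free terms $g$ cannot be enlarged.

\begin{proposition}\label{optimal}
Let $g\in\cG_p^m$ for some $m\in\bR$, and let $u$ be the solution of
$du=\Delta u\,dt+g^kdw_t^k$, $u(0)=0$ on $(0,T+1)$. Then, for every
$n\in\bR$,
$$N^{-1}\|g\|_{\cG_p^{n-1}}\leq\|u\|_{\bH_p^n(T+1)}\leq N\|g\|_{\cG_p^{n-1}},$$
where the value $+\infty$ is allowed.
\end{proposition}

\noindent{\bf Proof:} The upper bound is contained in Theorem
\ref{main}. For the lower bound, note that
$u_j(t,x)=\int_0^tT_{t-r}g_j^k(r,\cdot)(x)dw_r^k$. Let
$$B_j(t,x)=\Big(\int_0^t|T_{t-r}g_j(r,\cdot)(x)|^2dr\Big)^{1/2},
\qquad0<t<T+1 .$$
We use the Burkholder-Davis-Gundy and Doob inequalities for
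$l_2$-valued martingales at fixed $(t,x)$, and then (F1). This gives
$$\Big\|\Big(\sum_j4^{jn}B_j^2\Big)^{1/2}\Big\|_p\leq N\|u\|_{\bH_p^n(T+1)} .$$
For $0\leq v\leq4^{-j}$, the symbols
$e^{v|\zeta|^2}\psi_0(2^{-j-1}\zeta)$ have kernels bounded by
$N\Phi_j$. Therefore $|g_j|\leq N\Phi_j*|T_vg_j|$. By Minkowski's
inequality, $A_jg_j\leq N2^j\bM_xB_j$, and we conclude by (F2). $\Box$

\section{The Backward Equation}

In this section, $(\cF_t)$ is the augmented filtration generated by
$(w^k)_k$. We let $2<q<\infty$ and $p=q/(q-1)$, so that
$\theta=1-2/q$.

A pair $(U,V)\in\bH_q^2\times\bH_{q,2}^1$, with $V$ taking values in
$l_2$, is a {\bf solution} of (\ref{backward}) if, for every
$\phi\in C_0^\infty$ and for almost all $(\omega,t)$,
$$(U(t),\phi)=(\xi,\phi)+\int_t^T(LU+\Lambda^kV^k+F,\phi)dr
-\int_t^T(V^k,\phi)dw_r^k .$$
The right-hand side provides a continuous modification of $U$.

\begin{theorem}\label{main-backward}
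Assume (A1)-(A3) with $\alpha>1-2/q$. For any $F\in\bH_q^0$ and
$\xi\in L_q(\Omega,\cF_T;B_{q,q}^{2-2/q})$, equation (\ref{backward})
has a unique solution, and
\begin{equation}\label{backward-estimate}
\|U\|_{\bH_q^2}+\|V\|_{\bH_{q,2}^1}\leq N\Big(\|F\|_{\bH_q^0}
+\big(E\|\xi\|_{B_{q,q}^{2-2/q}}^q\big)^{1/q}\Big).
\end{equation}
The constant $N$ depends on the same quantities as in Theorem
\ref{main}.
\end{theorem}

\noindent{\bf Proof:} {\em Step 1. (Construction of the pair.)} Let
$f\in\bH_p^{-2}$ and $g\in\bH_{p,2}^{-1}\subset\cG_p^{-1}$. Let $u$ be
the solution of (\ref{general}) with $n=0$ and $u_0=0$, and put
$$\ell(f,g)=E(u(T),\xi)+E\int_0^T(u,F)dt .$$
The dual of $B_{p,p}^{-2/p}$ is $B_{q,q}^{2-2/q}$. By Theorem
\ref{main} and Corollary \ref{trace}, $\ell$ is a bounded functional on
$\bH_p^{-2}\times\bH_{p,2}^{-1}$, and its norm is at most the
right-hand side of (\ref{backward-estimate}).

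The dual of this space is $\bH_q^2\times\bH_{q,2}^1$. For the second
factor, this uses the boundedness of the predictable projection on
$L_q(\Omega;L_2(0,T))$, which is Stein's inequality \cite{stein70}.
Hence there is a pair $(U,V)$ which satisfies (\ref{backward-estimate})
and
\begin{equation}\label{duality}
\ell(f,g)=E\int_0^T\big[(f,U)+(g^k,V^k)\big]dt .
\end{equation}

{\em Step 2. (The pair is a solution.)} Fix $\phi\in C_0^\infty$. Let
$\mu$ and $\gamma$ be bounded predictable processes with values in
$\bR$ and $l_2$, and let
$$Y_t=\int_0^t\mu\,dr+\int_0^t\gamma^kdw^k .$$
Then $u=Y\phi$ lies in $\cH_p^0$, and solves (\ref{general}) with
$$f=\mu\phi-YL^*\phi\in\bH_p^{-2},\qquad
g^k=\gamma^k\phi-Y(\Lambda^k)^*\phi .$$
We have $g\in\bH_{p,2}^{-1}$, since $Y\sigma\phi$ and $Y\nu\phi$ lie in
$\bH_{p,2}^0$. Let $Z=(LU+\Lambda^kV^k+F,\phi)$, which is square
integrable on $\Omega\times(0,T)$. Relation (\ref{duality}) becomes
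\begin{equation}\label{scalar}
E\Big[Y_T(\xi,\phi)+\int_0^TYZ\,dt\Big]
=E\int_0^T\big[\mu(U,\phi)+\gamma^k(V^k,\phi)\big]dt .
\end{equation}

By the martingale representation theorem, the process
$\Psi_t=E[(\xi,\phi)+\int_t^TZ\,dr\,|\,\cF_t]$ satisfies
$d\Psi=-Z\,dt+\Xi^kdw^k$ for some square integrable $\Xi$. It\^o's
formula for $\Psi Y$ gives (\ref{scalar}), with $\Psi$ and $\Xi^k$ in
place of $(U,\phi)$ and $(V^k,\phi)$. Since $\mu$ and $\gamma$ are
arbitrary, $(U,\phi)=\Psi$ and $(V^k,\phi)=\Xi^k$ a.e. Thus $(U,V)$ is
a solution.

{\em Step 3. (Uniqueness.)} Let $(U,V)$ be a solution with $F=0$ and
$\xi=0$, and let $\varrho(x)=(1+|x|^2)^{-d/2}$. By H\"older's
inequality, $(\varrho U,\varrho V)\in\bH_2^2\times\bH_2^1$. This pair
solves an equation of the same form, with the same $a$ and $\sigma$,
with new bounded coefficients $b$ and $c$, and with $\nu$ replaced by
$\nu-\sigma^iD_i\varrho/\varrho$. These coefficients satisfy (A1)-(A3)
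with a larger $K$. So we may assume that
$(U,V)\in\bH_2^2\times\bH_2^1$.

For $f\in\bH_2^{-2}$, let $u\in\cH_2^0$ solve (\ref{general}) with
$n=0$, $g=0$ and $u_0=0$. It\^o's formula in $L_2$ for $(S_Ju,U)$
yields
$$0=E\int_0^T\big[(S_J(L^*u+f),U)-(S_Ju,LU+\Lambda^kV^k)
+(S_J(\Lambda^k)^*u,V^k)\big]dt .$$
Letting $J\to\infty$, we get $E\int_0^T(f,U)dt=0$. Hence $U=0$. Its
martingale part then vanishes, so $V=0$. $\Box$

\vspace{3mm}

Our last result shows that the H\"older exponent cannot be lowered. In
particular, uniform continuity of $\sigma$ is not sufficient for any
$q>2$.

\begin{theorem}\label{sharp}
Let $q>2$ and $0<\alpha<1-2/q$. There is a non-random function
$\sigma\in C^\alpha(\bR)$, with $|\sigma|\leq1$, such that the equation
$$-dU=(U_{xx}+\sigma(x)V_x^1+F)dt-V^kdw_t^k,\qquad U(2)=0,$$
has a sequence of solutions for which $\|F\|_{\bH_q^0}$ is constant and
$\|U_{xx}\|_{\bH_q^0}\to\infty$. Consequently, existence or uniqueness
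in $\bH_q^2\times\bH_{q,2}^1$ fails for some $F\in\bH_q^0$.
\end{theorem}

\noindent{\bf Proof:} Let
$\sigma(x)=c_0\sum_{m\geq1}2^{-m\alpha}\cos(2^mx)$, with $c_0>0$ such
that $|\sigma|\leq1$. Then $\sigma\in C^\alpha$, and (\ref{parabolic})
holds with $\kappa=1$. Let $\chi\neq0$ be a Schwartz function whose
Fourier transform is even, nonnegative and supported in
$\{1/4\leq|\zeta|\leq1/2\}$. Let $\psi$ be the Schwartz function with
$\psi'=\chi$, and put
$$\Theta(t)=\int_{t\vee1}^2T_{r-t}\psi\,dr,\qquad\mbox{so that}\quad
-\partial_t\Theta=\Theta_{xx}+1_{(1,2)}\psi .$$

For $R=2^m$, let $h=R\,1_{(0,R^{-2})}$ and $Y_t=\int_0^th\,dw^1$. We
define
$$F=1_{(1,2)}Y\psi,\qquad V^1=h\Theta,\qquad U=Y\Theta+U^0,$$
where $V^k=0$ for $k\geq2$ and
$$U^0(t)=\int_t^2h(r)T_{r-t}\big(\sigma\Theta_x(r)\big)dr .$$
It\^o's formula shows that $(U,V)$ satisfies the equation. Since $h$ is
bounded, (F3) gives $(U,V)\in\bH_q^2\times\bH_{q,2}^1$. For $t>1$, the
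variable $Y_t$ is standard normal, so $\|F\|_{\bH_q^0}$ does not depend
on $R$.

Let $\phi_R(x)=\cos(Rx)\chi(x)$. The Fourier transforms of $\sigma$,
$\Theta_x(r)$ and $\phi_R$ are all nonnegative. For $r\leq1$, the
transform of $\Theta_x(r)$ is at least $e^{-1/2}\hat\chi$. On the
support of $\hat\phi_R$, we have $R^2/4\leq\zeta^2\leq4R^2$. We use
Parseval's identity, and keep only the term of frequency $R$ in
$\sigma$. For $0<t<R^{-2}/2$, this gives
$$-(U_{xx}^0(t),\phi_R)\geq c_1R^{2-\alpha}\int_t^{R^{-2}}h(r)dr
\geq\frac{c_1}{2}R^{1-\alpha},$$
with $c_1>0$ independent of $R$. Now
$\|\phi_R\|_{L_p}\leq\|\chi\|_{L_p}$ and $EU=U^0$. By Jensen's
inequality,
$$\|U_{xx}\|_{\bH_q^0}\geq\|U_{xx}^0\|_{L_q((0,2)\times\bR)}
\geq c_2R^{1-\alpha-2/q}\to\infty .$$

Finally, if there were a unique solution for every $F$, then the map
$F\mapsto(U,V)$ would have a closed graph, and hence would be bounded.
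$\Box$

\begin{remark}
{\rm If we take $\sigma=0$ in this construction, then
$\|V\|_{\bH_q^0}$ is of order $R^{1-2/q}$. Hence the space
$\bH_{q,2}^1$ in (\ref{backward-estimate}) cannot be replaced by
$\bH_q^1$, even for the heat equation.}
\end{remark}

\appendix

\section{A vector-valued parabolic Littlewood-Paley inequality}

The operators $C_j$ of (\ref{def-C}) take $L_2$-averages in space and
time, so one might expect to control them by maximal functions only for
$p>2$. We show that, if the short time average $A_j$ is kept in the
norm, then the estimate holds for all $p>1$. As in the appendix of
\cite{balan09}, the proof rests on a pointwise bound by iterated
maximal functions. The bound (\ref{peetre}) below is a simple case of
Peetre's maximal inequality.

\begin{theorem}\label{LP}
Let $1<p<\infty$ and $\eta,\lambda\in(0,1]$. For any sequence $(F_j)_j$
of measurable functions on $\bR^{d+1}$,
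$$\int_{\bR^{d+1}}\Big(\sum_j\big[C_j(\Phi_j*|F_j|)\big]^2\Big)^{p/2}dx\,dt
\leq N\int_{\bR^{d+1}}\Big(\sum_j(A_jF_j)^2\Big)^{p/2}dx\,dt,$$
where $N$ depends only on $d,p,\eta$ and $\lambda$.
\end{theorem}

\noindent{\bf Proof:} By (F2), it suffices to prove that
\begin{equation}\label{pointwise}
C_j(\Phi_j*|F|)\leq N\,\bM_t\bM_xG,\qquad\mbox{where }G=A_jF .
\end{equation}

First, for any function $v\geq0$ on $\bR^d$,
\begin{equation}\label{peetre}
\Phi_j*v(y)\leq N(1+2^j|x-y|)^d\,\bM_xv(x).
\end{equation}
Indeed, on the ball $|y'-x|\leq2|x-y|+2^{-j}$ we use
$\Phi_j\leq2^{jd}$. Outside this ball, we use
$\Phi_j(y-y')\leq N\Phi_j(x-y')$. By Minkowski's inequality and
(\ref{peetre}), for every $t'$,
\begin{equation}\label{space}
A_j(\Phi_j*|F|)(t',y)\leq N(1+2^j|x-y|)^d\,\bM_xG(t',x).
\end{equation}

Next, let $\delta=4^{-j}$. If $t'<r<t'+\delta$, then
$(t'-\delta,t')\subset(r-2\delta,r)$. Hence
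$G(t',\cdot)\leq G(r,\cdot)+G(r-\delta,\cdot)$. We average over $r$ and
apply $\bM_x$. For $t'=t-m\delta$ with $m\geq0$, we obtain
\begin{equation}\label{time}
\bM_xG(t',x)\leq\frac1\delta\int_{t'-\delta}^{t'+\delta}\bM_xG(r,x)dr
\leq2(m+1)\,\bM_t\bM_xG(t,x).
\end{equation}

Finally, we split the time integral in (\ref{def-C}) into intervals of
length $\delta$, and use (\ref{space}) and (\ref{time}):
\begin{eqnarray*}
\lefteqn{\big[C_j(\Phi_j*|F|)(t,x)\big]^2\leq\sum_{m\geq0}e^{-\lambda m}
\int_{\bR^d}\big[A_j(\Phi_j*|F|)(t-m\delta,y)\big]^2\varphi_j(x-y)dy}\\
&&\leq N\big[\bM_t\bM_xG(t,x)\big]^2\sum_{m\geq0}(m+1)^2e^{-\lambda m}
\int_{\bR^d}\frac{(1+|y|)^{2d}}{(1+\eta^2|y|^2)^{2d}}dy .
\end{eqnarray*}
The series and the integral are finite, which proves
(\ref{pointwise}). $\Box$

\end{document}
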